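\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\newcommand{\Hn}{\mathcal{H}^n}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{On soap films of least area in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a shortest stationary geodesic net on a positively curved two-sphere is a simple closed geodesic. In a closed manifold of positive Ricci curvature and dimension at least three, we prove that a stationary foam of least area is an embedded minimal hypersurface, smooth outside a set of codimension seven. A metric of positive sectional curvature on the three-sphere shows that this fails for general stationary integral varifolds.
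\end{abstract}

\maketitle

\section{Introduction}

Calabi and Cao \cite{CC} proved that a shortest closed geodesic on a convex two-sphere is simple. Closed geodesics are not the only critical points of length. There are also \emph{geodesic nets}: finite graphs with geodesic edges and positive integer multiplicities, such that the weighted unit tangents add up to zero at each vertex. These are the objects that Morse theory on one-cycles produces in general, and little is known about them (see \cite{HM}, \cite{NP}). One is led to ask:

\begin{question}\label{q1}
Can a geodesic net on a positively curved two-sphere be shorter than every closed geodesic?
\end{question}

In closed manifolds of dimension $3$ to $7$, Song \cite{So} showed that an immersed closed minimal hypersurface of least area is embedded. The counterpart of a net is now a soap film, whose sheets may meet along junctions.

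\begin{question}\label{q2}
Can a closed soap film in a manifold of positive Ricci curvature have less area than every closed minimal hypersurface?
\end{question}

Among hypersurfaces without junctions, the least area problem is well understood. It is governed by the Almgren--Pitts width $W$ (\cite{Z}, \cite{MR}). When $\Ric>0$ and the ambient dimension is at least three, $W$ is the area of a minimal hypersurface that bounds a region (\cite{Z}, \cite{KMN}, \cite{B}; see \cite[Theorem 2.25]{CGSST}).

The arguments of Calabi--Cao and Song place the given hypersurface in a sweepout, by shrinking the regions on one side of it and growing those on the other. A film with a triple junction does not have two sides. If one sweeps out its three regions in turn, some sheet is counted twice. Without a curvature assumption this loss is real: on the three-legged starfish there is a net shorter than every closed geodesic (Section \ref{examples}).

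We answer both questions. Let $M^{n+1}$ be a closed connected Riemannian manifold. A \emph{film} is a nonzero stationary integral $n$-varifold $V$ in $M$. We write $\Sigma$ for its support and call the components of $M\setminus\Sigma$ its \emph{chambers}. The \emph{wall} $\Sigma_w$ is the union of the reduced boundaries of the chambers, and the \emph{slit} is $\Sigma_s=\Sigma\setminus\Sigma_w$. A film is a \emph{foam} if $\Hn(\Sigma_s)=0$, that is, if almost every point of it lies between two different chambers. We assume nothing about its singularities.

\begin{theorem}[Foams of least area]\label{main}
Suppose $\Ric>0$ and $n\geq1$. Every film in $M$ satisfies
\begin{equation}\label{mainineq}
W\leq \Hn(\Sigma_w)+2\Hn(\Sigma_s).
\end{equation}
In particular every foam has mass at least $W$. If $n\geq 2$, a foam of mass $W$ has multiplicity one and is a smooth embedded minimal hypersurface outside a closed set of dimension at most $n-7$.
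\end{theorem}

Since a bounding minimal hypersurface is a foam, for $n\geq2$ the least mass of a foam is exactly $W$. On the two-sphere we can drop the condition on the slit.

\begin{theorem}[Shortest nets]\label{nets}
On a two-sphere of positive curvature, every geodesic net is at least as long as the shortest closed geodesic. If equality holds, the net is a simple closed geodesic of multiplicity one.
\end{theorem}

In dimension three we cannot drop it, even when $M$ is simply connected.

\begin{theorem}[A small singular film]\label{counter}
There is a metric of positive sectional curvature on $S^3$ with a film whose area is less than that of every closed minimal surface. The film has multiplicity one and is smooth away from one circle of triple junctions.
\end{theorem}

\begin{remark}
For $n\geq2$ we do not know whether a film can have mass less than $W$ if it disconnects $M$. By \eqref{mainineq}, such a film would have multiplicity one on a part of its slit of positive area.
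\end{remark}

To prove Theorem \ref{main} we do not build a sweepout through the film. Call a set \emph{small} if it can be shrunk to the empty set with perimeter below $W$. If \eqref{mainineq} failed, the maximum principle would make every chamber small, and we could group the chambers into three small sets with total interface less than $W$. Below the level $W$, smallness is both an open and a closed condition. We could therefore minimize the interface among such partitions and obtain a stable foam with three cells. Positive Ricci curvature forbids this. With only three cells there are no tetrahedral points, so the known regularity theory suffices in every dimension.

\begin{remark}
Adelstein and Vargas Pallete \cite{AV} proved that stationary $\theta$-graphs on positively curved two-spheres are unstable, and used this to bound the shortest closed geodesic by three times the diameter. Theirs is the closest earlier argument that we know. The variations in Section \ref{instability}, and the cancellation of their junction terms, are those of Milman and Neeman \cite{MN1}. Proposition \ref{partition} is modeled on the tangle axiom of Robertson and Seymour \cite{RS}.
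\end{remark}

\section{Sweepouts and small sets}

Sets are identified up to measure zero, and $P(E)$ denotes the perimeter of $E\subset M$. A \emph{path} is an $L^1$-continuous family $\{E_t\}_{t\in[0,1]}$ of sets of finite perimeter. The width is
\[
W=\inf\Big\{\sup_t P(E_t)\;:\;\{E_t\}\text{ is a path from }\emptyset\text{ to }M\Big\}.
\]
It is positive by the isoperimetric inequality.

Write $E\sim F$ if there is a path from $E$ to $F$ with $\sup_tP(E_t)<W$. We call $E$ \emph{small} if $E\sim\emptyset$ and \emph{large} if $E\sim M$. Thus $E$ is large exactly when $M\setminus E$ is small. By the definition of $W$, no set is both small and large.

\begin{lemma}[Interpolation]\label{interpolation}
For every $\Lambda<W$ there is $\delta>0$ such that $E\sim F$ whenever $P(E),P(F)\leq\Lambda$ and $\Vol(E\triangle F)<\delta$.
\end{lemma}

\begin{proof}
By \cite[Lemma 1.12]{CLS}, for each $\varepsilon>0$ there is $\delta>0$ with the following property. Two nested sets of perimeter at most $\Lambda$, whose volumes differ by less than $\delta$, are joined by a path with perimeters at most $\Lambda+\varepsilon$. Take $\varepsilon<W-\Lambda$. Since $P(E\cap F)+P(E\cup F)\leq P(E)+P(F)$, one of $E\cap F$ and $E\cup F$ has perimeter at most $\Lambda$. Join it to $E$ and to $F$.
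\end{proof}

Min-max theory enters the proof of Theorem \ref{main} only in the equality case. We use it in the following form (\cite{P}, \cite{SS}; see \cite[Section 1]{CLS}).

\begin{theorem}[Almgren--Pitts, Schoen--Simon]\label{minmax}
Let $n\geq2$, and let $\{E_t\}$ be a nested path from $\emptyset$ to $M$ with $P(E_t)\leq W$ for all $t$. Then there are times $t_j\to t_0$ with $P(E_{t_j})\to W$, and a film $V'$ of mass $W$, such that
\begin{enumerate}
\item $\|V'\|\geq \Hn\llcorner\partial^*E_{t_0}$;
\item the support of $V'$ is a smooth embedded minimal hypersurface outside a closed set of dimension at most $n-7$.
\end{enumerate}
\end{theorem}

For a partition $\mathcal E=(E_1,\dots,E_k)$ of $M$ into sets of finite perimeter, some of which may be empty, the \emph{interface} is
\[
T(\mathcal E)=\frac12\sum_iP(E_i).
\]
Merging cells does not increase $T$. In particular, every union of cells has perimeter at most $T(\mathcal E)$.

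From now until Section \ref{examples} we assume that $\Ric\geq\kappa$ for a constant $\kappa>0$.

\section{Maximum principle and shrinking a chamber}

Let $V$ be a film with chambers $C_1,C_2,\dots$, and set $\mu=\|V\|$ and $d=\dist(\cdot,\Sigma)$. By the monotonicity formula, $\mu=\theta\,\Hn\llcorner\Sigma$ with $\theta\geq1$, and
\begin{equation}\label{density}
\mu(B_r(x))\geq c_0r^n\qquad\text{for }x\in\Sigma\text{ and small }r.
\end{equation}
Each chamber has finite perimeter because $\partial C_i\subset\Sigma$, and a point lies in at most two of the reduced boundaries $\partial^*C_i$. By \cite[Theorem 4.17]{AFP}, almost every point of $\Sigma_w$ lies in exactly two. Hence
\begin{equation}\label{wall}
\sum_iP(C_i)=2\Hn(\Sigma_w).
\end{equation}

In this section we extend the Heintze--Karcher comparison \cite{HK} to the chambers. We use White's maximum principle \cite{W}: if $f$ is smooth, $f|_\Sigma$ has a local maximum at $x$, and $\nabla f(x)\neq0$, then the trace of $D^2f(x)$ on $\nabla f(x)^\perp$ is at most $0$.

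\begin{lemma}[Laplacian of the distance]\label{laplacian}
On $M\setminus\Sigma$ we have $\Delta d\leq-\kappa d$ in the sense of distributions.
\end{lemma}

\begin{proof}
By \cite{I} it is enough to check the inequality in the viscosity sense. Let $\varphi$ be smooth, with $\varphi\leq d$ near $y$ and $\varphi(y)=d(y)=l>0$. Let $\gamma:[0,l]\to M$ be a unit speed geodesic from a nearest point $x\in\Sigma$ to $y$. For small $s>0$ the function $l-s+\dist(\gamma(l-s),\cdot)$ is smooth near $y$ and touches $\varphi$ from above at $y$. Therefore
\begin{equation}\label{radial}
\nabla\varphi(y)=\gamma'(l),\qquad D^2\varphi(\gamma'(l),\gamma'(l))\leq0.
\end{equation}

Let $\Pi_s$ be parallel transport along $\gamma$. For $z$ near $x$, consider the curve
\[
s\mapsto\exp_{\gamma(s)}\big(\Pi_s\exp_x^{-1}z\big),\qquad 0\leq s\leq l,
\]
which starts at $z$. Let $\Psi(z)$ be its endpoint and $\lambda(z)$ its length. If $z\in\Sigma$ then $\varphi(\Psi(z))\leq d(\Psi(z))\leq\lambda(z)$, with equality at $x$. Thus the restriction of $f=\varphi\circ\Psi-\lambda$ to $\Sigma$ has a local maximum at $x$.

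The first variation of length gives $\nabla\lambda(x)=0$, so $\nabla f(x)=\gamma'(0)$. The map $\Psi$ sends geodesics through $x$ to geodesics through $y$. The maximum principle and the second variation of length now give
\[
0\geq\tr_{\gamma'(0)^\perp}D^2f(x)=\tr_{\gamma'(l)^\perp}D^2\varphi(y)+\int_0^l\Ric(\gamma',\gamma')\,ds.
\]
With \eqref{radial} this yields $\Delta\varphi(y)\leq-\kappa l$.
\end{proof}

The next lemma is the Riemannian form of a standard fact \cite[Theorem 2.104]{AFP}.

\begin{lemma}[Minkowski content]\label{minkowski}
As $t\to0$ we have $t^{-1}\Vol\{d<t\}\to2\Hn(\Sigma)$.
\end{lemma}

\begin{proof}
By Fubini's theorem, $\Vol\{d<t\}=\int g_t\,d\mu$, where
\[
g_t(x)=\int_{B_{2t}(x)\cap\{d<t\}}\frac{dy}{\mu(B_{2t}(y))}.
\]
By \eqref{density}, $g_t/t$ is uniformly bounded. At $\mu$-almost every $x$ the blow-ups of $\mu$ converge to $\theta(x)\Hn\llcorner H$ for a hyperplane $H$. By \eqref{density} again, the blow-ups of $\Sigma$ converge to $H$ locally in Hausdorff distance. At such a point,
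\[
\frac{g_t(x)}t\to\frac1{\theta(x)}\int_{B_2\cap\{\dist(\cdot,H)<1\}}\frac{dy}{\Hn(H\cap B_2(y))}=\frac2{\theta(x)}.
\]
The last equality holds because the slice of $B_2$ through $y$ parallel to $H$ has area $\Hn(H\cap B_2(y))$. We conclude by dominated convergence.
\end{proof}

\begin{proposition}[Shrinking a chamber]\label{shrinking}
There are numbers $c_i\geq P(C_i)$ with $\sum_i(c_i-P(C_i))\leq2\Hn(\Sigma_s)$ such that
\begin{equation}\label{decay}
P(C_i\cap\{d>t\})\leq c_i\,e^{-\kappa t^2/2}\qquad\text{for all }t\geq0.
\end{equation}
In particular, $C_i$ is small if $c_i<W$.
\end{proposition}

\begin{proof}
Since $|\nabla d|=1$ almost everywhere, the level sets of $d$ have measure zero. So the sets $C_i\cap\{d>t\}$ form a path from $C_i$ to $\emptyset$. Let $p_i(t)$ be their perimeters.

Test Lemma \ref{laplacian} with $\eta(d)\mathbf 1_{C_i}$, where $0\leq\eta\in C_c^\infty(0,\infty)$. The coarea formula gives
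\[
-\int\eta'(t)p_i(t)\,dt\leq-\kappa\int t\,\eta(t)p_i(t)\,dt.
\]
Hence $e^{\kappa t^2/2}p_i(t)$ agrees almost everywhere with a nonincreasing function. Its limit at $0$ is
\[
c_i=\lim_{t\to0}t^{-1}\Vol(C_i\cap\{d<t\}).
\]
This proves \eqref{decay} for almost every $t$, and then for every $t\geq0$ by lower semicontinuity of perimeter. At $t=0$ we get $P(C_i)\leq c_i$. Finally, Fatou's lemma and Lemma \ref{minkowski} give $\sum_ic_i\leq2\Hn(\Sigma)$, from which we subtract \eqref{wall}.
\end{proof}

\section{Instability of partitions}\label{instability}

We call a partition $\mathcal F=(F_1,F_2,F_3)$ \emph{locally minimal} if:
\begin{enumerate}[label=(\roman*)]
\item for some $r>0$, no change of $\mathcal F$ inside a ball of radius $r$ decreases $T$;
\item for every smooth family of diffeomorphisms $\Phi_t$ with $\Phi_0=\mathrm{id}$, we have $T(\Phi_t\mathcal F)\geq T(\mathcal F)$ when $|t|$ is small.
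\end{enumerate}

We recall the regularity that follows from (i). It is due to Almgren \cite{Al}, Taylor \cite{T} and Simon \cite{Si}. Smoothness up to the junction is due to Kinderlehrer, Nirenberg and Spruck \cite{KNS}. See also \cite{CES}, and \cite[Section 2]{MN2} for the Riemannian setting.

\begin{theorem}[Regularity of three-cell partitions]\label{regularity}
Suppose $\mathcal F$ satisfies \textup{(i)}, and let $\Gamma$ be the closure of $\bigcup_i\partial^*F_i$. There is a closed set $Z\subset\Gamma$ of dimension at most $n-3$, empty if $n\leq2$, such that near each point of $\Gamma\setminus Z$ one of the following holds:
\begin{enumerate}
\item $\Gamma$ is a smooth minimal hypersurface between two different cells;
\item $\Gamma$ consists of three such hypersurfaces, smooth up to a common boundary, where they meet at angles $2\pi/3$.
\end{enumerate}
\end{theorem}

For general partitions there is also a stratum of dimension $n-2$ modeled on the tetrahedral cone. That cone has four pairwise adjacent regions, so it does not occur with three cells.

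\begin{proposition}[No stable partitions]\label{nostable}
If $\mathcal F$ is locally minimal, then one of its cells is $M$.
\end{proposition}

\begin{proof}
Let $J$ be the set of points on the common boundaries in case (2). Let $\Gamma_{ij}$ be the hypersurface between $F_i$ and $F_j$, with unit normal $n_{ij}$ pointing into $F_j$ and outward conormal $\eta_{ij}$ along $J$. The index $s$ runs over $12$, $23$, $31$. Along $J$ we have $\sum_sn_s=0$ and $\sum_s\eta_s=0$.

\emph{Step 1: the second variation} (compare \cite{HMRR}). Let $X$ be a smooth vector field with compact support in $M\setminus Z$ that is orthogonal to $J$ along $J$. Set $\Phi_t(y)=\exp_y(tX(y))$ and $f_s=\langle X,n_s\rangle$.

Extend each $\Gamma_s$ slightly past $J$. Then $\Phi_t(\Gamma_s)$ is a normal graph over a domain $\Omega_{s,t}$ in the extension, and its height is $tf_s+O(t^2)$ in $C^1$. Since $\Gamma_s$ is minimal,
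\[
\Hn(\Phi_t(\Gamma_s))=\Hn(\Omega_{s,t})+\frac{t^2}2\int_{\Gamma_s}\Big(|\nabla f_s|^2-\big(|A|^2+\Ric(n_s,n_s)\big)f_s^2\Big)+O(t^3).
\]

To compute the first term we use Fermi coordinates $(z,\sigma,\rho)$. Here $z\in J$, $\sigma$ is the signed distance from $J$ inside the extended sheet in the direction $\eta_s$, and $\rho$ is the signed distance from the sheet. Through a point $p\in J$, the $\sigma$-line is a geodesic of the sheet and the $\rho$-line is a geodesic of $M$. So the geodesic $\Phi_t(p)$ has $z=p+O(t^2)$ and
\[
\sigma=t\langle X,\eta_s\rangle-t^2b_s\langle X,\eta_s\rangle\langle X,n_s\rangle+O(t^3),
\]
where $b_s(p)$ is the mixed Christoffel symbol. The area element of the sheet is $(1+h_s\sigma+O(\sigma^2))\,dz\,d\sigma$ with $h_s=\Div_J\eta_s$. The terms of first order in $t$ cancel when we sum over $s$, and we obtain
\[
\sum_s\big(\Hn(\Omega_{s,t})-\Hn(\Gamma_s)\big)=t^2\int_JB(X)+O(t^3),
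\]
where
\[
B(X)=\sum_s\Big(\tfrac12h_s\langle X,\eta_s\rangle^2-b_s\langle X,\eta_s\rangle\langle X,n_s\rangle\Big).
\]
This is a quadratic form on the normal plane of $J$. Since $\eta_s\perp n_s$, its trace is
\begin{equation}\label{traceless}
\tr B=\tfrac12\Div_J\Big(\sum_s\eta_s\Big)=0.
\end{equation}
Condition (ii) and $\Ric\geq\kappa$ now imply
\begin{equation}\label{stability}
\frac12\sum_s\int_{\Gamma_s}\big(|\nabla f_s|^2-\kappa f_s^2\big)+\int_JB(X)\geq0.
\end{equation}

\emph{Step 2: three vector fields.} For $k=1,2,3$ we construct a smooth field $X^k$ on $M\setminus Z$, orthogonal to $J$, with
\begin{equation}\label{offset}
\langle X^k,n_{ij}\rangle=\delta_{ik}-\delta_{jk}\quad\text{on }\Gamma_{ij}.
\end{equation}
These conditions are affine, so by a partition of unity it suffices to meet them locally. This is clear away from $J$.

Near a point of $J$, extend the three normals smoothly. Solve the equations for $n_{12}$ and $n_{23}$ by a field in the span of these two vectors. The error in the third equation vanishes on $J$, because the right-hand sides of \eqref{offset} add up to zero. On $\Gamma_{31}$ the error is therefore a smooth multiple of the signed distance $\rho_{12}$ from the extension of $\Gamma_{12}$. Let $Y$ be a field orthogonal to $n_{23}$ with $\langle Y,n_{31}\rangle=1$. Adding a suitable smooth multiple of $\rho_{12}Y$ removes the error and preserves the other conditions.

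\emph{Step 3: summation.} Along $J$ the vectors $X^1,X^2,X^3$ have length $2/\sqrt3$ and are parallel to $\eta_{23},\eta_{31},\eta_{12}$ respectively. By \eqref{traceless}, $\sum_kB(X^k)=2\tr B=0$. Let $\psi\in C_c^\infty(M\setminus Z)$. We apply \eqref{stability} to $\psi X^k$ and sum over $k$, which gives
\[
\kappa\int_\Gamma\psi^2\leq\int_\Gamma|\nabla\psi|^2.
\]
Condition (i) implies $\Hn(\Gamma\cap B_r(x))\leq Cr^n$, and $Z$ is either empty or $\mathcal H^{n-2}$-null. The usual covering argument therefore provides cutoff functions $\psi_j\to1$ on $\Gamma\setminus Z$ with $\int_\Gamma|\nabla\psi_j|^2\to0$. Hence $\Hn(\Gamma)=0$. As $M$ is connected, one cell is $M$.
\end{proof}

\section{Constrained minimization}

We now minimize among the partitions that can be reached from a given one below the level $W$. Minimization over sets reachable below a prescribed level appears, for a single set, in \cite[Lemma 3.2]{KL} and \cite{CLS}.

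\begin{proposition}[One cell is large]\label{partition}
If $\mathcal E=(E_1,\dots,E_k)$ is a partition with $T(\mathcal E)<W$, then one of its cells is large.
\end{proposition}

\begin{proof}
Suppose first that $k=3$. Let $\mathcal K$ be the set of partitions $\mathcal F=(F_1,F_2,F_3)$ such that $T(\mathcal F)\leq T(\mathcal E)$ and $F_i\sim E_i$ for each $i$. It contains $\mathcal E$.

Every cell of a partition with $T\leq T(\mathcal E)$ has perimeter at most $T(\mathcal E)<W$. By Lemma \ref{interpolation}, $\mathcal K$ is open and closed in the $L^1$-compact set $\{T\leq T(\mathcal E)\}$. Because it is closed, $T$ has a minimizer $\mathcal F$ in $\mathcal K$. Because it is open, no partition sufficiently $L^1$-close to $\mathcal F$ has smaller interface. Thus $\mathcal F$ is locally minimal. By Proposition \ref{nostable} some $F_i$ is $M$, and so $E_i$ is large.

Applying this case to $(E,M\setminus E,\emptyset)$, we see that
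\begin{equation}\label{dichotomy}
\text{every set with }P(E)<W\text{ is small or large.}
\end{equation}

Now let $k$ be arbitrary and suppose that no cell is large. Then all cells are small. Put $U_j=E_1\cup\dots\cup E_j$. Since $U_k=M$ is not small, there is a $j$ such that $U_j$ is small and $U_{j+1}$ is not. By \eqref{dichotomy}, $U_{j+1}$ is large. Then
\begin{equation}\label{three}
(U_j,\;E_{j+1},\;M\setminus U_{j+1})
\end{equation}
is a partition into three small sets with interface at most $T(\mathcal E)$. This contradicts the case $k=3$.
\end{proof}

\section{Proof of the main theorem}

Let $V$ be a film. By \eqref{wall}, the volume and the perimeter of $\bigcup_{i>k}C_i$ tend to zero as $k\to\infty$. By Lemma \ref{interpolation} we can fix $k$ so that this set is small. The partition
\[
\mathcal C=\Big(C_1,\dots,C_k,\bigcup_{i>k}C_i\Big)
\]
satisfies $T(\mathcal C)\leq\Hn(\Sigma_w)$. It also follows from \eqref{wall} that every union of chambers has perimeter at most $\Hn(\Sigma_w)$.

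\begin{proof}[Proof of \eqref{mainineq}]
Suppose $\Hn(\Sigma_w)+2\Hn(\Sigma_s)<W$. The numbers in Proposition \ref{shrinking} then satisfy $c_i\leq P(C_i)+2\Hn(\Sigma_s)<W$. So $\mathcal C$ is a partition into small sets with $T(\mathcal C)<W$, contrary to Proposition \ref{partition}.
\end{proof}

In the equality case we first show that the foam has two sides. This step holds for all $n\geq1$.

\begin{lemma}[Two-coloring]\label{coloring}
Let $V$ be a foam of mass $W$. Then $\|V\|=\Hn\llcorner\partial^*R$ for some union of chambers $R$.
\end{lemma}

\begin{proof}
By \eqref{mainineq} we have $W\leq\Hn(\Sigma)\leq\|V\|(M)=W$, so $\|V\|=\Hn\llcorner\Sigma$. It remains to find a union of chambers with perimeter $W$.

Suppose that all unions have perimeter less than $W$. As $c_i=P(C_i)$ for a foam, every chamber is small. Group the cells of $\mathcal C$ as in \eqref{three}, using \eqref{dichotomy}. We obtain a partition $\mathcal E=(E_1,E_2,E_3)$ into small sets with $T(\mathcal E)\leq W$. Fix $\Lambda$ with $\max_iP(E_i)<\Lambda<W$.

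We claim that $\mathcal E$ is locally minimal. Suppose that $\mathcal F$ agrees with $\mathcal E$ outside a ball $B$ of radius $r$ and that $T(\mathcal F)<T(\mathcal E)$. Then
\[
P(F_i)\leq P(E_i)+\sum_jP(F_j;\overline B)\leq P(E_i)+\sum_jP(E_j;\overline B).
\]
The last sum tends to zero with $r$, uniformly in the center of $B$. For small $r$ we thus have $P(F_i)\leq\Lambda$, and Lemma \ref{interpolation} shows that every $F_i$ is small. Since $T(\mathcal F)<W$, this contradicts Proposition \ref{partition}, and (i) follows. For small $|t|$ the cells of $\Phi_t\mathcal E$ are small by the same lemma, and (ii) follows in the same way.

By Proposition \ref{nostable} some $E_i$ is $M$. But $M$ is not small.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $n\geq2$, let $V$ be a foam of mass $W$, and take $R$ from Lemma \ref{coloring}. Let $R'$ be the union of the other chambers. Each of the sums $\sum_{C_i\subset R}P(C_i)$ and $\sum_{C_i\subset R'}P(C_i)$ is at least $P(R)=W$. By \eqref{wall} both are equal to $W$. Define
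\[
R_t=\begin{cases}R\cap\{d>-t\}&\text{if }t\leq0,\\ M\setminus(R'\cap\{d>t\})&\text{if }t\geq0.\end{cases}
\]
For $|t|\leq\operatorname{diam}M$ this is a nested path from $\emptyset$ to $M$. By Proposition \ref{shrinking},
\[
P(R_t)\leq We^{-\kappa t^2/2}.
\]
When we apply Theorem \ref{minmax} to this path, the time $t_0$ must therefore be $0$. So $\|V'\|\geq\Hn\llcorner\partial^*R=\|V\|$. The two films have the same mass, and hence $V=V'$.
\end{proof}

\section{Geodesic nets}

In this section $M$ is a two-sphere of positive curvature. Its films are exactly the geodesic nets \cite{AA}, and some closed geodesic has length at most $W$ (\cite{CC}, \cite{CM}). To prove Theorem \ref{nets} we show that every net has mass $m\geq W$, and then examine equality. A component of a net is again a net, so we may assume that the net is connected.

We regard the net as an embedded graph with no vertices of degree two. By the balancing condition, the angle between consecutive edges at a vertex is less than $\pi$. So the metric completion of each chamber is a disk bounded by a convex geodesic polygon. We will use the following fact for nets and for some auxiliary graphs.

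\begin{lemma}[Convex faces]\label{convex}
Consider a face of a connected graph with geodesic edges. If all its angles are at most $\pi$ and its boundary walk has length less than $W$, then it is small.
\end{lemma}

\begin{proof}
Each level set of the distance from the boundary of the face is contained in the image of part of the boundary walk under the normal exponential map. Up to the cut locus this map does not increase length, since the curvature is positive.
\end{proof}

A \emph{bridge} is an edge whose removal disconnects the net. Equivalently, it has the same chamber on both sides. So a net is a foam exactly when it has no bridge. Inequality \eqref{mainineq} counts each bridge twice. We will recover this loss by cutting along short loops.

Let $e$ be a bridge of multiplicity $\theta$ with endpoints $v_1,v_2$, and let $D$ be the completion of its chamber. Each $x\in e$ corresponds to two points $x^\pm\in\partial D$. Let $\ell(x)$ be their distance in $D$. This function is $2$-Lipschitz on $e$. Cutting $e$ at $x$ divides the net in two, and we write $m_i(x)$ for the mass of the part containing $v_i$.

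\begin{lemma}[Loops around a bridge]\label{loops}
For $i=1,2$, the function $m_i-\ell$ is nonnegative on $e$ and increases strictly as $x$ moves away from $v_i$.
\end{lemma}

\begin{proof}
Take $i=1$. Let $\alpha^\pm$ be the angles of $D$ at $v_1^\pm$. The other edges at $v_1$ span a sector of angle $\beta=2\pi-\alpha^+-\alpha^-$, and there are at least two of them. If $\beta<\pi$, projecting the balancing condition onto the bisector of this sector gives
\begin{equation}\label{balance}
2\cos(\beta/2)\leq\theta.
\end{equation}

Let $x$ be an interior point of $e$. Since $D$ is convex and $x^\pm$ lie inside different sides, a shortest path from $x^+$ to $x^-$ is a geodesic that meets $\partial D$ only at its ends, and does so transversally. Consider the part of $D$ that it cuts off and that contains $v_1^\pm$. Let $a,b\in(0,\pi)$ be the angles of this part at $x^\pm$. By the Gauss--Bonnet theorem,
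\[
(\pi-a)+(\pi-b)+(\pi-\alpha^+)+(\pi-\alpha^-)<2\pi,
\]
that is, $a+b>\beta$. By the first variation formula, the upper derivative of $\ell$ in the direction away from $v_1$ is at most
\[
\cos a+\cos b=2\cos\frac{a+b}2\cos\frac{a-b}2.
\]
If $a+b\geq\pi$ this is at most $0$. Otherwise it is less than $2\cos(\beta/2)$, and \eqref{balance} applies. In both cases it is less than $\theta$, which is the derivative of $m_1$. This proves strict monotonicity.

It remains to show that $\ell(v_1)\leq m_1(v_1)$. We use induction on the number of bridges on the $v_1$ side of $e$. Remove the interiors of all bridges from the net, and let $K$ be the component containing $v_1$. Follow $\partial D$ from $v_1^+$ to $v_1^-$ without traversing $e$. This walk uses each edge of $K$ at most once. Whenever it leaves $K$ along a bridge $e'$, it returns along $e'$. By the induction hypothesis and monotonicity, this excursion can be replaced by a path in $D$ whose length is at most the mass of $e'$ and of everything beyond it. The resulting path has length at most $m_1(v_1)$.
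\end{proof}

\begin{proposition}[Nets with bridges]\label{bridges}
A net with a bridge has mass $m>W$.
\end{proposition}

\begin{proof}
Suppose $m\leq W$. We have $m_1+m_2=m$, so by Lemma \ref{loops} and compactness there is $\delta>0$ such that on every bridge
\begin{equation}\label{margin}
2\ell\leq m-\delta,\qquad \ell(v_1)\leq m_2(v_1)-\delta,\qquad \ell(v_2)\leq m_1(v_2)-\delta.
\end{equation}
Fix $\varepsilon<\delta/4$, smaller than half the length of each bridge. On each bridge, mark the points $x_1,x_2$ at distance $\varepsilon$ from $v_1,v_2$ respectively.

For each interior point $x$ of a bridge, choose a shortest path from $x^+$ to $x^-$. It closes up in $M$ to a simple loop $\sigma_x$, which crosses the net at $x$ and meets it nowhere else. Loops based at different points are disjoint. Indeed, two shortest paths in $D$ with four distinct endpoints meet at most once, and transversally, while two closed curves on a sphere cross an even number of times. Let $O_i(x)$ be the disk bounded by $\sigma_x$ that contains $v_i$.

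We claim that on each bridge, $O_2(x_1)$ or $O_1(x_2)$ is small. Suppose that $O_2(x_1)$ is not. Then $O_1(x_1)$ is small by \eqref{dichotomy}. Assume that $O_1(x)$ is small, and let $x'$ be at most $\varepsilon$ further along the bridge. The region $Q$ between $\sigma_x$ and $\sigma_{x'}$, cut along the bridge, is a convex quadrilateral. By \eqref{margin} its boundary walk has length at most $m-\delta+2\varepsilon<W$, so $Q$ is small. The partition $(O_1(x),Q,O_2(x'))$ has interface less than $W$. By Proposition \ref{partition}, $O_2(x')$ is large, and so $O_1(x')$ is small. After finitely many steps we reach $x_2$, which proves the claim.

Orient the bridge toward $v_1$ if $O_2(x_1)$ is small, and toward $v_2$ otherwise. The bridges are the edges of a finite tree, whose vertices are the components left after removing them. Hence there is a component $K$ such that all bridges at $K$ point toward $K$.

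Form a connected graph $G$ from $K$ by adding, for each bridge at $K$, the segment from $K$ to the nearer marked point and the loop at that point. The faces of $G$ that lie behind these loops are small by the choice of orientation. Every other face is convex, and its boundary walk uses each added segment at most twice and every other edge at most once.

By \eqref{margin}, a loop together with two copies of its segment is shorter than the mass of the bridge and of everything beyond it, by at least $\delta-4\varepsilon$. So the length of $G$, with the added segments counted twice, is less than $m\leq W$. By Lemma \ref{convex}, the faces of $G$ form a partition into small sets with interface less than $W$. This contradicts Proposition \ref{partition}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nets}]
Theorem \ref{main} and Proposition \ref{bridges} show that every net has mass at least $W$. In particular, $W$ is the length of a shortest closed geodesic.

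Suppose $m=W$. Then the net is connected and has no bridge. By Lemma \ref{coloring} it has multiplicity one and all its vertices have even degree. Assume that there is a vertex. By Euler's formula there are at least three chambers. Call a chamber \emph{full} if it borders every edge. At most one chamber is full, and the chambers that are not full are small by Lemma \ref{convex}.

Consider an angle of the full chamber if there is one, and an angle of any chamber otherwise. We claim that it is at least $2\pi/3$. If it is smaller, replace short initial segments of its two sides by a shorter tripod, with center on the bisector and with the same three endpoints. The chamber containing the angle stays convex and its perimeter decreases, so it is small afterwards. The chambers across the two sides are not full. They change by an arbitrarily small amount in area and perimeter, so they remain small by Lemma \ref{interpolation}. The other chambers are unchanged. We have produced a partition into small sets with interface less than $W$, which is impossible.

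Since every vertex has degree at least four, the claim shows that there is a full chamber. It occupies every second angle at each vertex, so all degrees are exactly four. Four unit vectors in the plane with sum zero form two opposite pairs. The net is therefore a union of closed geodesics. Each of them has length at least $W$, so the net is a single shortest closed geodesic. By the theorem of Calabi and Cao \cite{CC} this geodesic is simple, contrary to our assumption that there is a vertex.
\end{proof}

\section{Examples}\label{examples}

The two examples below show that the hypotheses on the curvature and on the slit are needed.

\subsection{The starfish}
Double an ideal hyperbolic triangle to obtain the thrice-punctured sphere. The perpendiculars from the center of the triangle to its sides have length $\frac12\log3$. They double to a $\theta$-shaped foam of length $3\log3<3.3$. The shortest closed geodesics of this surface are figure eights, of length $2\operatorname{arccosh}3>3.5$.

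Cut off the cusps very far out and close them with rotationally symmetric caps whose parallels are strictly convex. No closed geodesic is contained in a leg, so any closed geodesic that reaches a cap is very long. On the resulting sphere the foam is shorter than every closed geodesic.

\subsection{A Seifert three-sphere}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $B$ be the double of the triangle with angles $\pi/2,\pi/3,\pi/6$ and hypotenuse $1$. Call the corresponding vertices $p_2,p_3,p_6$. The side $p_2p_3$ has length $1/2$. The surface $B$ is the quotient, by a rotation of order six, of the hexagonal torus with shortest closed geodesic $\sqrt3$ and area $3\sqrt3/2$.

Round off $B$ at $p_6$ with a small convex cap. This gives a smooth orbifold metric with cone points of orders $2$ and $3$ and curvature $K\geq0$. Let $\overline K>0$ be the mean of $K$, and solve $\Delta u=K-\overline K$. For small $s>0$, multiplying the metric by $e^{2su}$ makes the curvature positive. In this way we obtain positively curved orbifold metrics $h_j$ that converge to the flat metric smoothly away from $p_6$, and whose areas converge to the area of $B$.

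This orbifold is the quotient of $S^3\subset\mathbb C^2$ by the circle action $(z,w)\mapsto(e^{2it}z,e^{3it}w)$. Choose a connection form $\vartheta_j$ whose curvature is a constant multiple $2a_j$ of the area form of $h_j$. The Euler number is not zero, so $a_j\neq0$. Set
\[
g_j=h_j+\varepsilon_j^2\vartheta_j^2.
\]
The fibers are geodesics, and the regular ones have length $2\pi\varepsilon_j$. With $\tau_j=\varepsilon_ja_j$, the curvature operator of $g_j$ has eigenvalues $\tau_j^2$, $\tau_j^2$ and $K_{h_j}-3\tau_j^2$. We choose $\varepsilon_j\to0$ so that these are positive.

Let $V_j$ be the preimage of an $h_j$-shortest path from $p_2$ to $p_3$. It is minimal away from the two singular fibers. Over $p_2$ two sheets meet at angle $\pi$, so $V_j$ is smooth there. Over $p_3$ three sheets meet at equal angles. Thus $V_j$ is a film, and
\begin{equation}\label{upper}
\limsup_{j\to\infty}\frac{\|V_j\|(S^3)}{2\pi\varepsilon_j}\leq\frac12.
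\end{equation}

We claim that the widths $W_j$ of $g_j$ satisfy
\begin{equation}\label{lower}
\liminf_{j\to\infty}\frac{W_j}{2\pi\varepsilon_j}\geq\frac1{\sqrt3}.
\end{equation}
Every path from $\emptyset$ to $S^3$ contains a set of half volume. So if \eqref{lower} fails, there are $\lambda<1/\sqrt3$ and, along a subsequence, sets $E_j$ of half volume with $P(E_j)\leq2\pi\varepsilon_j\lambda$. Let $u_j:B\to[0,1]$ be the average of $\mathbf 1_{E_j}$ over the fibers.

A vector field on $B$ supported away from the vertices has the same divergence as its horizontal lift. Hence, away from the vertices, $u_j$ has total variation at most $\lambda$ with respect to $h_j$. Almost every fiber over $\{0<u_j<1\}$ meets $\partial^*E_j$, so this set has area at most $P(E_j)\to0$. A subsequence of $u_j$ therefore converges in $L^1$ to the indicator function of a set in $B$ with half the area and with perimeter at most $\lambda$.

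The preimage of this set in the torus has area $3\sqrt3/4$ and perimeter at most $6\lambda<2\sqrt3$. Isoperimetric regions of at most half the area in a flat torus are round disks or bands \cite{HHM}. Here such a disk has perimeter $(3\sqrt3\,\pi)^{1/2}>2\sqrt3$, and a band has perimeter at least $2\sqrt3$. This contradiction proves \eqref{lower}.

By \eqref{upper} and \eqref{lower}, $V_j$ has mass less than $W_j$ for large $j$. A closed minimal surface of least area in $(S^3,g_j)$ exists and is embedded \cite{So}. It bounds a region, so it is a foam, and by Theorem \ref{main} its area is at least $W_j$.
\end{proof}

\end{document}
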